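\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fl}{(-\Delta)^s}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\de}{{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Stable solutions of fractional semilinear equations]{Stable solutions of fractional semilinear equations up to the optimal dimension}
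\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which stable solutions of $(-\Delta)^su=f(u)$ are regular, for every $s\in(0,1)$ and for nonnegative convex nonlinearities. We prove an interior H\"older estimate, independent of $f$, for $n\leq 7$ and all $s$, for $n=8$ and $s>0.282\ldots$, and for $n=9$ and $s>0.632\ldots$. In all other cases the estimate is false. As a corollary, in these dimensions the extremal solution is locally bounded in every smooth domain, and bounded if the domain is convex.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The regularity of stable solutions of $-\Delta u=f(u)$ has been studied since the work of M.G.~Crandall \& P.H.~Rabinowitz \cite{CR} on exponential and power nonlinearities. The function $-2\log|x|$ is an unbounded stable solution when $n\geq10$, and H.~Brezis \cite{Bre} asked whether singularities can occur in lower dimensions for a general convex $f$ (see also \cite{BV}). After partial answers for $n\leq 3$ \cite{Ne}, for $n\leq4$ \cite{Ca}, and in the radial case \cite{CC}, X.~Cabr\'e, A.~Figalli, X.~Ros-Oton \& J.~Serra \cite{CFRS} proved that stable solutions are H\"older continuous up to dimension~$9$. The same question for the fractional Laplacian was raised by X.~Ros-Oton \& J.~Serra \cite{RS}. To discuss it, we first fix the setting.
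\vskip3pt

Let $s\in(0,1)$, and let $\fl$ be the Fourier multiplier of symbol $|\xi|^{2s}$ on $\R^n$. It acts on the space $L^1_s$ of functions such that
$$\|u\|_{L^1_s}:=\int_{\R^n}\frac{|u(x)|}{(1+|x|)^{n+2s}}\,\de x<\infty\,.$$
We call $f$ an {\sl admissible nonlinearity} if it is a smooth, convex, and nonnegative function on an interval of $\R$.

\begin{definition}
Let $\Omega\subset\R^n$ be open, and let $u\in L^1_s$ map $\Omega$ into a compact subset of the interval on which $f$ is defined. We say that $u$ is a bounded stable solution in $\Omega$ if
\begin{equation}\label{eq}
\fl u=f(u)\quad\text{in $\Omega$}\,,
\end{equation}
and
\begin{equation}\label{stab}
\int_\Omega f'(u)\psi^2\,\de x\leq\int_{\R^n}\big|(-\Delta)^{\frac s2}\psi\big|^2\,\de x\qquad\forall\psi\in C_c^\infty(\Omega)\,.
\end{equation}
\end{definition}

Such a solution is smooth in $\Omega$ by linear theory. The issue is to find an estimate which does not involve $f$ or the supremum of $u$, and thus survives in the limit. The obstruction is again logarithmic. For $n>2s$, the function $u_\star(x):=-2s\log|x|$ solves $\fl u_\star=L_{n,s}\,e^{u_\star}$, and Hardy's inequality (see \cite{Herb,Ya})
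\begin{equation}\label{hardy}
H_{n,s}\int_{\R^n}\frac{\psi^2}{|x|^{2s}}\,\de x\leq\int_{\R^n}\big|(-\Delta)^{\frac s2}\psi\big|^2\,\de x
\end{equation}
holds with sharp constant $H_{n,s}$, where
$$L_{n,s}:=4^s\,\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac n2-s)}\quad\text{and}\quad H_{n,s}:=4^s\,\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}\,.$$
Hence $u_\star$ is unstable exactly when
\begin{equation}\label{cond}
L_{n,s}>H_{n,s}\,.
\end{equation}
Condition \eqref{cond} holds for $2s<n\leq7$ and fails for $n\geq10$. For $n=8$ and $n=9$, it amounts to $s>0.282\ldots$ and $s>0.632\ldots$ respectively, see \cite{Ro} and Lemma~\ref{lemcond}. Stable solutions are expected to be regular under \eqref{cond}, see \cite{RS,Ro,CSP}.

To our knowledge, the results in this direction are the following. For a general convex nonlinearity, the extremal solution (defined below) is bounded if $n<4s$ \cite{RS}. For $s=1/2$, X.~Cabr\'e \& T.~Sanz-Perela \cite{CSP} obtained an interior H\"older estimate for $n\leq4$, the expected range being $n\leq 8$. Radial solutions are bounded for $2\leq n<2\big(s+2+\sqrt{2(s+1)}\big)$ by \cite{SP}, see also \cite{CDDS} for the spectral Laplacian. The threshold \eqref{cond} has been reached for the exponential nonlinearity, in convex domains symmetric about the coordinate hyperplanes \cite{Ro} and in Liouville theorems \cite{HY1} (see also \cite{HY2} for partial regularity).
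\vskip3pt

Our main result establishes the interior estimate in the whole expected range.

\begin{theorem}\label{thm1}
Let $s\in(0,1)$. Assume that $n\leq7$, or that $n\geq 8$ and \eqref{cond} holds. There exist $\eps\in(0,1)$ and $C>0$, depending only on $n$ and $s$, such that
$$\|u\|_{C^{0,\eps}(B_{1/2})}\leq C\|u\|_{L^1_s}$$
for every admissible nonlinearity $f$ and every bounded stable solution $u$ in $B_1$.
\end{theorem}

The range cannot be enlarged. This is a standard consequence of the stability of $u_\star$, and we include the proof for completeness.

\begin{theorem}\label{thm2}
Assume that $n\geq8$ and that \eqref{cond} fails. There exist admissible nonlinearities $f_k$, and corresponding bounded stable solutions $u_k$ in $B_1$, such that $\sup_k\|u_k\|_{L^1_s}<\infty$ and $\sup_{B_{1/2}}u_k\to\infty$.
\end{theorem}

Consider now a smooth bounded domain $\Omega$, and $f\in C^1([0,\infty))$ nondecreasing with $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. By \cite{RS}, the problem
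\begin{equation}\label{gelfand}
\fl u=\lambda f(u)\ \text{ in $\Omega$}\,,\qquad u=0\ \text{ in $\R^n\setminus\Omega$}
\end{equation}
has a minimal bounded solution $u_\lambda$ for $0<\lambda<\lambda^*$, and no bounded solution for $\lambda>\lambda^*$, for some finite $\lambda^*>0$. Each $u_\lambda$ is positive in $\Omega$ and satisfies the stability inequality. As $\lambda\uparrow\lambda^*$, $u_\lambda$ increases to a weak solution $u^*\in L^1(\Omega)$, the {\sl extremal solution}.

\begin{corollary}\label{cor}
Let $n$ and $s$ be as in Theorem~\ref{thm1}, and assume that $f$ is convex. Then $u^*\in L^\infty_{\rm loc}(\Omega)$. If $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$.
\end{corollary}

The proof of Theorem~\ref{thm1} uses a comparison with Hardy's inequality, as in the regularity theorem of V.~Millot \& M.~Pegon for minimizing $1/2$-harmonic maps into spheres \cite[Proposition~4.7]{MP}. They rule out a homogeneous singularity by testing the second variation with radial functions and comparing the outcome with the sharp fractional Hardy constant. The trace of the map on the unit circle has no symmetry a priori, and they control it through its harmonic extension to the disc. Comparisons with Hardy constants are also used in \cite{BV,Ro}, and for nonlocal minimal cones in \cite{DdPW,CCS,Ts}.

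For a general $f$ there is no homogeneous blow-up to work with, so we make the comparison on all spheres at once. Let $h_r$ be the harmonic extension to $B_r$ of the restriction of $u$ to $\partial B_r$, and set
$$Tu(x):=x\cdot\nabla(h_{r}-u)(x)\quad\text{for $|x|=r$}\,.$$
Our test function is the positive part of $Tu$, multiplied by a radial weight close to the optimal profile in \eqref{hardy}. For radial $u$, $Tu$ reduces to $-x\cdot\nabla u$, the function used in \cite{CC,CDDS,SP,CFRS,CSP}. The harmonic extension brings three properties.
\begin{itemize}
\item[(i)] The convexity of $f$ gives $T(f(u))\leq f'(u)Tu$ (Lemma~\ref{lemT}). Its role loosely resembles that of the rigidity of free boundary minimal discs in \cite{MP}.
\item[(ii)] The operator $T$ intertwines $\fl$ with an operator derived from the fractional Laplacian of $\R^{n+2}$. The latter obeys a maximum principle, which allows us to take positive parts (Lemmas~\ref{lemint} and \ref{lemkato}).
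\item[(iii)] The resulting quadratic form is diagonalized by the Mellin transform and spherical harmonics. Its value on the lowest mode is $L_{n,s}-H_{n,s}$. If this value is positive, then the form is positive on every mode (Proposition~\ref{propcoer}).
\end{itemize}
The inequality between Gamma functions behind (iii) is proved in the appendix.

Compared with \cite{CFRS}, two questions are left open. We do not know whether the convexity of $f$ can be dropped, and we have no estimate near the boundary of a nonconvex domain.

\subsection*{Notation}
We write $B_r(x)$ for the open ball of $\R^n$, and $B_r:=B_r(0)$. For a function $w$, we set $w_\pm:=\max(\pm w,0)$. From now on $n\geq3$, except in the reduction which opens Section~\ref{secthm1}.
\vskip3pt

\noindent$\bullet$ We identify $\R^n\setminus\{0\}$ with the cylinder $\Cy:=\R\times\Sp^{n-1}$ through $x=r\sigma$, $r=e^t$. The pairing $\langle\cdot,\cdot\rangle$ is the one of $L^2(\Cy,\de t\,\de\sigma)$. We denote by $\mathscr S(\Cy)$ the space of smooth functions whose derivatives all decay faster than any power of $|t|$. A {\sl cut-off} is a smooth function of $t$, with values in $[0,1]$, whose derivative has compact support.
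\vskip3pt

\noindent$\bullet$ We set
$$\alpha:=\frac{n-2s}{4}\quad\text{and}\quad G(z):=\frac{\Gamma(z+s)}{\Gamma(z)}\,,$$
so that $L_{n,s}=4^sG(1)G(2\alpha)$ and $H_{n,s}=4^sG(\alpha)^2$.
\vskip3pt

Unless stated otherwise, $C$ and $c_0$ are positive constants which depend only on $n$ and $s$.

\section{Mellin multipliers \& the fractional Laplacian}

\subsection{Multipliers on the cylinder}
A function on $\Cy$ decomposes into modes $e^{-i\tau t}Y_\ell(\sigma)$, where $\tau\in\R$ and $Y_\ell$ is a spherical harmonic of degree $\ell$. Set $\langle\ell,\tau\rangle:=1+\ell+|\tau|$. The Sobolev space $H^k(\Cy)$, $k\in\R$, is defined by the weight $\langle\ell,\tau\rangle^{k}$ on these modes. For functions supported in a fixed annulus, its norm is equivalent to that of $H^k(\R^n)$.

We call $\mathfrak m(\ell,\tau)$ a {\sl symbol of order $k$} if $|\partial_\tau^j\mathfrak m|\leq C_j\langle\ell,\tau\rangle^{k-j}$ for every $j\geq0$, and we write $\mathfrak m(D)$ for the operator which multiplies each mode by $\mathfrak m(\ell,\tau)$. An operator has {\sl order $k$} if it is bounded from $H^{k'}(\Cy)$ to $H^{k'-k}(\Cy)$ for every $k'$. Thus $\mathfrak m(D)$ has order $k$, and multiplication by a cut-off has order $0$.

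\begin{lemma}\label{lemcomm}
If $\mathfrak m$ is a symbol of order $k$ and $\zeta$ is a cut-off, then $[\zeta,\mathfrak m(D)]$ has order $k-1$, and $[\zeta,[\zeta,\mathfrak m(D)]]$ has order $k-2$.
\end{lemma}

\begin{proof}
Write $\zeta'(t)=\int b(\lambda)e^{i\lambda t}\,\de\lambda$ with $b$ in the Schwartz class. For each $\ell$, the operator $\mathfrak m(D)$ is a convolution in $t$. Since $\zeta(t)-\zeta(t')=(t-t')\int_0^1\zeta'(\theta t+(1-\theta)t')\,\de\theta$, we get
$$[\zeta,\mathfrak m(D)]=-i\int_0^1\!\!\int_\R b(\lambda)\,e^{i\theta\lambda t}\,(\partial_\tau\mathfrak m)(D)\,e^{i(1-\theta)\lambda t}\,\de\lambda\,\de\theta\,.$$
Multiplication by $e^{i\lambda t}$ has norm at most $(1+|\lambda|)^{|k'|}$ on $H^{k'}(\Cy)$, which gives the first claim. This multiplication commutes with $\zeta$, so the second claim follows by applying the formula twice.
\end{proof}

\subsection{Homogeneous functions and Hardy's inequality}
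By Stirling's formula, on any half-plane $\{\Re z\geq z_0>0\}$ the modulus $|G(z)|$ is comparable to $|z|^s$, and
\begin{equation}\label{stirling}
G^{(j)}(z)=O(|z|^{s-j})\,,\qquad \frac{G'(z)}{G(z)}=\frac sz+O(|z|^{-2})\,.
\end{equation}
We recall the action of $\fl$ on homogeneous functions, see e.g. \cite{Ya,DKK}. In $\R^N$ with $N\geq3$, for $0<\Re\gamma<N-2s$ and away from the origin,
\begin{equation}\label{homog}
\fl\big(r^{-\gamma}Y_\ell\big)=\lambda^N_\ell(\gamma)\,r^{-\gamma-2s}Y_\ell\,,\qquad
\lambda_\ell^N(\gamma):=4^s\,G\Big(\frac{\ell+\gamma}2\Big)G\Big(\frac{\ell+N-\gamma}2-s\Big)\,.
\end{equation}
By superposition, if $0<k<N-2s$ and $\Psi\in\mathscr S(\R\times\Sp^{N-1})$, then $r^{k+2s}\fl(r^{-k}\Psi)$ is the image of $\Psi$ under the multiplier $\lambda^N_\ell(k+i\tau)$.

For $N=n$ and $k=2\alpha$, this multiplier is the real symbol of order $2s$
$$\mathfrak a(\ell,\tau):=4^s\,\Big|G\Big(\frac\ell2+\alpha+\frac{i\tau}2\Big)\Big|^2\,,$$
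and $\mathfrak a(0,0)=H_{n,s}$. We set $\cA:=\mathfrak a(D)$. If $u$ is a bounded stable solution in $B_4$, then \eqref{stab} applied to $\psi=r^{-2\alpha}\Psi$ reads
\begin{equation}\label{stabcyl}
\int_\Cy r^{2s}f'(u)\Psi^2\,\de t\,\de\sigma\leq\langle\Psi,\cA\Psi\rangle\,.
\end{equation}
Since $f'(u)$ is bounded, this extends by density to every $\Psi\in H^s(\Cy)$ vanishing for $r\geq1$.

\subsection{The positive part of a subsolution}
Taking the positive part is not a bounded operation in a Sobolev space of negative order. The next lemma shows that it is locally bounded on subsolutions of a stable equation. It is close in spirit to the $BV$ estimate of \cite{CSV}.

\begin{lemma}\label{lempos}
Let $O\subset\R^n$ be a bounded open set, $\zeta\in C_c^\infty(O)$, and $V\in L^\infty(O)$. Assume that $\int V\psi^2\leq\int|(-\Delta)^{\frac s2}\psi|^2$ for every $\psi\in C_c^\infty(O)$. If $w\in H^s(\R^n)$ is smooth in $O$ and satisfies $\fl w\leq Vw+h$ in $O$, then
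$$\|\zeta w_+\|_{H^{s-1}(\R^n)}\leq C_\zeta\big(\|w\|_{H^{s-1}(\R^n)}+\|h\|_{C^1(O)}\big)\,.$$
\end{lemma}

\begin{proof}
We use the extension of \cite{CS}. For $g\in H^s(\R^n)$, it is the function $g^\e(x,z)$, $z>0$, whose Fourier transform in $x$ is $\widehat g(\xi)\phi(|\xi|z)$. Here $\phi$ is a fixed positive continuous function with exponential decay and $\phi(0)=1$. For a suitable $d_s>0$, the form $\mathcal D(U,U'):=d_s\int z^{1-2s}\nabla U\cdot\nabla U'$ satisfies $\mathcal D(g^\e,U)=\int U(\cdot,0)\fl g$ for every $U$ of finite energy. Plancherel's theorem gives, for $R\in\{1,2\}$,
\begin{equation}\label{equiv}
\int_{\{0<z<R\}}z^{1-2s}|g^\e|^2\ \simeq\ \|g\|^2_{H^{s-1}(\R^n)}\,.
\end{equation}
Let $\eta(x,z):=\zeta(x)\eta_0(z)$, where $\eta_0$ is smooth, $\eta_0(0)=1$, and $\eta_0(z)=0$ for $z\geq2$. Set $U:=\eta\,(w^\e)_+$ and $Z:=(\zeta w_+)^\e$. The inequality for $w$ and the assumption on $V$ yield
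\begin{align*}
\mathcal D(U,U)-d_s\int z^{1-2s}(w^\e)_+^2|\nabla\eta|^2&=\mathcal D\big(w^\e,\eta^2(w^\e)_+\big)\\
&\leq\int V(\zeta w_+)^2+\int\zeta^2w_+h\leq\mathcal D(Z,Z)+\int\zeta^2w_+h\,.
\end{align*}
The function $U-Z$ has zero trace, so $\mathcal D(Z,U-Z)=0$. Hence, by \eqref{equiv},
$$\mathcal D(U-Z,U-Z)\leq C_\zeta\|w\|^2_{H^{s-1}}+\|\zeta w_+\|_{H^{s-1}}\|\zeta h\|_{H^{1-s}}\,.$$
Integrating $\partial_z(U-Z)$ from $z=0$, we see that the left hand side controls $\int_{\{z<1\}}z^{1-2s}|U-Z|^2$. Since $|U|\leq C_\zeta|w^\e|$, the same bound holds for $\int_{\{z<1\}}z^{1-2s}|Z|^2$. We conclude by \eqref{equiv} and Young's inequality.
\end{proof}

\section{Harmonic extension of the traces on spheres}

\subsection{The operator $T$}
Let $\Lambda$ be the Dirichlet-to-Neumann operator of the unit ball, that is $\Lambda Y_\ell=\ell Y_\ell$. We let it act on the variable $\sigma$. The operator of the introduction is then
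$$T=-\partial_t+\Lambda\,,\qquad T(r^{-\gamma}Y_\ell)=(\ell+\gamma)\,r^{-\gamma}Y_\ell\,.$$
The values of $Tv$ on a sphere $\partial B_r$ depend only on $v$ near that sphere.

\begin{lemma}\label{lemT}
Let $v$ be smooth in $\overline{B_R}$, with $R\leq4$.
\begin{itemize}
\item[(i)] If $\overline v(r)$ is the mean of $v$ over $\partial B_r$, then the mean of $Tv$ over $\partial B_r$ is $-r\,\overline v'(r)$.
\item[(ii)] In $B_R$, each derivative of $Tv$ with respect to $(t,\sigma)$ is bounded by $r$ times a $C^k$ norm of $v$. In particular, $Tv$ is Lipschitz.
\item[(iii)] If $f$ is smooth and convex, then $T(f(v))\leq f'(v)Tv$.
\item[(iv)] If $v\in C_c^\infty(B_4)$, then $\|Tv\|_{H^{s-1}(\R^n)}\leq C\|v\|_{H^s(\R^n)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) holds because $\Lambda v$ has zero mean on spheres. Item (ii) holds because $v-v(0)$ satisfies such bounds, and $\Lambda$ maps $C^{k+2}(\Sp^{n-1})$ into $C^k(\Sp^{n-1})$.

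Item (iii) is an inequality of C\'ordoba--C\'ordoba type \cite{CoCo}. Fix $x$, and consider $F:=f(v)-f(v(x))-f'(v(x))(v-v(x))$. Then $F\geq0$ and $F(x)=0$. The harmonic extension of $F$ from the sphere through $x$ is minimal at $x$, so $\Lambda F(x)\leq0$. Since $\partial_tF(x)=0$, we obtain $TF(x)\leq0$.

For (iv), let $\theta\in C_c^\infty(\R^n)$ be radial and equal to $1$ on $B_4$. We have $\|\Lambda\psi\|_{L^2(\Sp^{n-1})}\leq\|\nabla_\sigma\psi\|_{L^2(\Sp^{n-1})}$. Hence $\theta T$ and its adjoint $(\partial_t+n+\Lambda)\theta$ map $H^1(\R^n)$ into $L^2(\R^n)$. By duality and interpolation, $\theta T$ maps $H^s(\R^n)$ into $H^{s-1}(\R^n)$.
\end{proof}

\subsection{Lifting to $\R^{n+2}$}
For $\eps\in[0,1/2]$, we define $\cM_\eps:=\mathfrak m_\eps(D)$, where
$$\mathfrak m_\eps(\ell,\tau):=\lambda_\ell^{n+2}(2-\eps+i\tau)=4^s\,G\Big(\frac\ell2+1+\frac{i\tau-\eps}2\Big)G\Big(\frac\ell2+2\alpha-\frac{i\tau-\eps}2\Big)\,.$$
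By \eqref{stirling}, $\mathfrak m_\eps$ is a symbol of order $2s$, and $\mathfrak m_\eps-\mathfrak a$ is a symbol of order $2s-1$. Both $\cM_\eps$ and $\cA$ preserve real valued functions. Note that $\mathfrak m_0(0,0)=L_{n,s}$.

\begin{lemma}\label{lemint}
For $v\in C_c^\infty(\R^n)$, we have in $\R^n\setminus\{0\}$,
\begin{align}
\label{int1}\fl(Tv)&=T\big(\fl v\big)-2s\fl v\,,\\
\label{int2}\cM_\eps(r^{-\eps}Tv)&=r^{2s-\eps}\,T\big(\fl v\big)\,.
\end{align}
\end{lemma}

\begin{proof}
Both $r^{2\alpha}v$ and $r^{2\alpha}Tv$ belong to $\mathscr S(\Cy)$. We expand them in modes, that is, we write $v$ and $Tv$ as superpositions of the functions $r^{-\gamma}Y_\ell$ with $\Re\gamma=2\alpha$. On such a function, $r^{2s}T\fl$ acts by the factor $(\ell+\gamma+2s)\lambda_\ell^n(\gamma)$, and $r^{2s}\fl T$ by the factor $(\ell+\gamma)\lambda^n_\ell(\gamma)$. This proves \eqref{int1}.

The relation $zG(z+1)=(z+s)G(z)$ gives
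$$(\ell+\gamma+2s)\,\lambda_\ell^n(\gamma)=(\ell+\gamma)\,\lambda_\ell^{n+2}(\gamma+2)\,.$$
Thus $r^{2s}T\fl v$ is obtained by multiplying the coefficients of $Tv$ by $\lambda^{n+2}_\ell(\gamma+2)$. This factor is holomorphic, with polynomial growth, in a neighborhood of the strip $-1/2\leq\Re\gamma\leq2\alpha$. The coefficients of $Tv$ are holomorphic for $\Re\gamma>-1$ and decay rapidly in the strip, by Lemma~\ref{lemT}(ii). Moving the line of integration to $\Re\gamma=-\eps$ yields \eqref{int2}.
\end{proof}

\begin{lemma}\label{lemkato}
If $\Psi\in\mathscr S(\Cy)$ is real valued and $\zeta$ is a cut-off, then $\langle\zeta^2\Psi_+,\cM_\eps\Psi_-\rangle\leq0$.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $\Psi\in C_c^\infty(\Cy)$ be nonnegative, with $\Psi(t_0,\sigma_0)=0$. We claim that $\cM_\eps\Psi(t_0,\sigma_0)\leq0$.

Write points of $\Sp^{n+1}$ as $(\omega,\omega')\in\R^n\times\R^2$. Let $\widetilde\Psi(t,\omega,\omega')$ be the value at $\omega$ of the harmonic extension of $\Psi(t,\cdot)$ to the closed unit ball of $\R^n$. Then $\widetilde\Psi\in C_c^\infty(\R\times\Sp^{n+1})$ is nonnegative, and it agrees with $\Psi$ on $\{\omega'=0\}$. A homogeneous harmonic polynomial on $\R^n$ is also one on $\R^{n+2}$. Hence this lifting sends spherical harmonics of degree $\ell$ on $\Sp^{n-1}$ to spherical harmonics of degree $\ell$ on $\Sp^{n+1}$. By \eqref{homog} with $N=n+2$,
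$$\cM_\eps\Psi=\Big[r^{2-\eps+2s}\,(-\Delta_{\R^{n+2}})^s\big(r^{\eps-2}\widetilde\Psi\big)\Big]_{|\omega'=0}\,.$$
The function $r^{\eps-2}\widetilde\Psi$ has a global minimum at $e^{t_0}(\sigma_0,0)$, so its fractional Laplacian is nonpositive there.
\vskip5pt

\noindent{\it Step 2.} By Step 1, $\langle\zeta^2\Psi_1,\cM_\eps\Psi_2\rangle\leq0$ whenever $\Psi_1,\Psi_2\in C_c^\infty(\Cy)$ are nonnegative and have disjoint supports. For $\Psi\in\mathscr S(\Cy)$ and $k>0$, the functions $(\Psi-k)_+$ and $(\Psi+k)_-$ are Lipschitz with disjoint compact supports, and they converge to $\Psi_\pm$ in $H^1(\Cy)$ as $k\to0$. We mollify them and pass to the limit, using that $\cM_\eps$ has order $2s\leq 2$.
\end{proof}

\subsection{Comparison with Hardy's inequality}

\begin{proposition}\label{propcoer}
Assume \eqref{cond}. There exist $\eps\in(0,s/2)$ and $c_0>0$ such that
$$\big\langle\Psi,(\cM_\eps-\cA)\Psi\big\rangle\geq c_0\|\Psi\|^2_{H^{s-1}(\Cy)}$$
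for every real valued $\Psi\in H^1(\Cy)$.
\end{proposition}

\begin{proof}
Set $\rho_\eps:=\mathfrak m_\eps/\mathfrak a$. Since $\mathfrak a$ is comparable to $\langle\ell,\tau\rangle^{2s}$, it suffices to show that $\Re\rho_\eps-1\geq c_0\langle\ell,\tau\rangle^{-2}$. For $\eps=0$, this is Proposition~\ref{propgamma}. Moreover,
$$\frac{\partial_\eps\rho_\eps}{\rho_\eps}=\frac12\Big(\frac{G'}{G}(z_2)-\frac{G'}G(z_1)\Big)\,,$$
where $z_1$ and $z_2$ are the two arguments of $G$ in the definition of $\mathfrak m_\eps$. The difference $z_2-\overline{z_1}$ is bounded. By \eqref{stirling}, the right hand side is $O(\langle\ell,\tau\rangle^{-1})$ and its real part is $O(\langle\ell,\tau\rangle^{-2})$. Since $\rho_\eps=1+O(\langle\ell,\tau\rangle^{-1})$, we get $|\Re\partial_\eps\rho_\eps|\leq C\langle\ell,\tau\rangle^{-2}$. The inequality therefore persists for small $\eps$.
\end{proof}

\section{Regularity of stable solutions}

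\subsection{Decay of spherical means}
In this subsection we assume \eqref{cond}. We fix $\eps$ as in Proposition~\ref{propcoer}, and write $\cM:=\cM_\eps$.

\begin{proposition}\label{propmean}
Let $f$ be admissible, and let $u$ be a bounded stable solution in $B_4$. Set $N:=\|u\|_{L^\infty(B_4)}^{1/2}\|u\|^{1/2}_{L^1_s}+\|u\|_{L^1_s}$. Then the mean $\overline u(r)$ of $u$ over $\partial B_r$ satisfies
$$u(0)-\overline u(r)\leq CNr^\eps\qquad\forall r\in(0,1/2]\,.$$
\end{proposition}

\begin{proof}
{\it Step 1.} Let $\chi\in C_c^\infty(B_4;[0,1])$ be equal to $1$ on $B_3$, and set $v:=\chi u$. With $c_{n,s}$ the constant in the kernel of $\fl$, we have
$$\int\big|(-\Delta)^{\frac s2}v\big|^2=\int\chi^2uf(u)+\frac{c_{n,s}}2\iint\frac{(\chi(x)-\chi(x'))^2}{|x-x'|^{n+2s}}\,u(x)u(x')\,\de x\,\de x'\,.$$
Since $f\geq0$ and $\int\chi^2f(u)=\int u\fl(\chi^2)\leq C\|u\|_{L^1_s}$, the first term is at most $CN^2$. So is the second one, because its integrand vanishes unless $x$ or $x'$ lies in $B_4$. Also $\|v\|_{L^2}\leq CN$. Setting $w:=Tv$, Lemma~\ref{lemT}(iv) gives
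\begin{equation}\label{wbound}
\|w\|_{H^{s-1}(\R^n)}\leq CN\,.
\end{equation}

In $B_3$ we have $\fl v=f(u)+h$, with $h:=-\fl((1-\chi)u)$. Each derivative of $h$ is bounded in $B_{5/2}$ by a constant times $\|u\|_{L^1_s}$. Write $V:=f'(u)$. Lemma~\ref{lemT}(iii) yields
\begin{equation}\label{sub}
T\big(\fl v\big)\leq Vw+Th\quad\text{in $B_{5/2}\setminus\{0\}$}\,.
\end{equation}
\vskip5pt

\noindent{\it Step 2.} We fix four cut-offs $\zeta_0$, $\zeta$, $\zeta_1$, and $\zeta_2$ such that
\begin{gather*}
\zeta_0=1\text{ for }r\leq\tfrac14\,,\quad\zeta_0=0\text{ for }r\geq\tfrac12\,,\qquad\quad \zeta=1\text{ for }r\leq\tfrac12\,,\quad\zeta=0\text{ for }r\geq1\,,\\
\zeta_1=1\text{ for }r\leq\tfrac32\,,\quad\zeta_1=0\text{ for }r\geq2\,,\qquad\quad \zeta_2=0\text{ for }r\leq1\,,\quad\zeta_2=1\text{ for }r\geq\tfrac32\,.
\end{gather*}
By Lemma~\ref{lemT}(ii), $\Phi:=r^{-\eps}w$ belongs to $\mathscr S(\Cy)$. We set
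$$\varphi:=\zeta_1\Phi_+\,,\qquad\varphi_{\rm in}:=\zeta_0\Phi_+=\zeta_0\zeta\varphi\,,\qquad\varphi_{\rm out}:=\varphi-\varphi_{\rm in}\,.$$
All three functions are in $H^1(\Cy)$. In the rest of the proof, $\|\cdot\|$ denotes the norm of $H^{s-1}(\Cy)$.

From \eqref{int1}, \eqref{sub}, and $f\geq0$, we obtain
$$\fl w\leq Vw+Th-2sh\quad\text{in $O:=\{1/8<|x|<5/2\}$}\,.$$
We apply Lemma~\ref{lempos} with the function $(\zeta_1-\zeta_0)r^{-\eps}\in C_c^\infty(O)$. In view of \eqref{wbound}, it gives
\begin{equation}\label{outer}
\|\varphi_{\rm out}\|\leq CN\,.
\end{equation}
\vskip5pt

\noindent{\it Step 3.} We now use stability at all scales. By \eqref{int2} and \eqref{sub},
$$\cM\Phi\leq r^{2s}V\Phi+r^{2s-\eps}Th\quad\text{for $r\leq1$}\,.$$
Lemma~\ref{lemT}(ii) shows that $\zeta r^{2s-\eps}Th$ has norm at most $CN$ in $H^1(\Cy)$. Next, $\Phi_2:=(1-\zeta_1)\Phi$ is supported in $\{3/2\leq r\leq4\}$, so $\|\Phi_2\|\leq CN$ by \eqref{wbound}. Since $\zeta\zeta_2=0$ and $\zeta_2\Phi_2=\Phi_2$, we have
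$$\zeta\cM\Phi_2=\zeta\,[\zeta_2,[\zeta_2,\cM]]\Phi_2\,.$$
By Lemma~\ref{lemcomm}, this function has norm at most $CN$ in $H^{1-s}(\Cy)$. We apply successively Lemma~\ref{lemkato} to $\zeta_1\Phi=\Phi-\Phi_2$, the bounds just obtained, and \eqref{stabcyl} to $\zeta\varphi$. This gives
\begin{align}
\nonumber\langle\zeta^2\varphi,\cM\varphi\rangle\leq\langle\zeta^2\varphi,\cM(\Phi-\Phi_2)\rangle&\leq\int_\Cy r^{2s}V(\zeta\varphi)^2\,\de t\,\de\sigma+CN\|\zeta\varphi\|\\
\label{main}&\leq\langle\zeta\varphi,\cA(\zeta\varphi)\rangle+CN\|\zeta\varphi\|\,.
\end{align}

It remains to move one factor $\zeta$ across $\cM$. The operator $[\cA,\zeta]$ is antisymmetric. Hence, for real valued $\Psi\in H^1(\Cy)$,
$$\langle\zeta\Psi,\cM(\zeta\Psi)\rangle-\langle\zeta^2\Psi,\cM\Psi\rangle=\mathfrak B(\Psi,\Psi)\,,$$
where
$$\mathfrak B(\Psi,\Psi'):=\big\langle\zeta\Psi,[\cM-\cA,\zeta]\Psi'\big\rangle+\frac12\big\langle\Psi,[\zeta,[\cA,\zeta]]\Psi'\big\rangle\,.$$
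By Lemma~\ref{lemcomm}, both operators in this formula have order $2s-2$. Thus $\mathfrak B$ is a bounded bilinear form on $H^{s-1}(\Cy)$. Since $\zeta\varphi_{\rm in}=\varphi_{\rm in}$, we have $\mathfrak B(\varphi_{\rm in},\varphi_{\rm in})=0$. Using \eqref{outer} and $\|\varphi_{\rm in}\|\leq C\|\zeta\varphi\|$, we deduce that
$$|\mathfrak B(\varphi,\varphi)|\leq CN\big(\|\zeta\varphi\|+N\big)\,.$$
Combining this with \eqref{main} and Proposition~\ref{propcoer} leads to
$$c_0\|\zeta\varphi\|^2\leq\big\langle\zeta\varphi,(\cM-\cA)(\zeta\varphi)\big\rangle\leq CN\big(\|\zeta\varphi\|+N\big)\,.$$
Therefore $\|\zeta\varphi\|\leq CN$.
\vskip5pt

\noindent{\it Step 4.} The function $\zeta\varphi$ is nonnegative, and it equals $r^{-\eps}(Tu)_+$ for $r\leq1/2$. We pair it with the translates in $t$ of a fixed nonnegative bump function. This yields
$$\int_{t_0-1}^{t_0}\int_{\Sp^{n-1}}(Tu)_+\,\de\sigma\,\de t\leq CNe^{\eps t_0}\qquad\forall t_0\leq-\log2\,.$$
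By Lemma~\ref{lemT}(i), it follows that $\overline u(r/e)-\overline u(r)\leq CNr^\eps$ for $r\leq1/2$. We conclude by summing over the radii $e^{-k}r$, $k\geq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{secthm1}
If $n\leq2$, we regard $u$ as a function on $\R^3$ which does not depend on the last $3-n$ variables. It solves the same equation in the unit ball of $\R^3$, and its $L^1_s$ norm changes by a bounded factor. It is stable there, by \eqref{stab} on each slice and the inequality $(|\xi|^2+|\xi'|^2)^s\geq|\xi|^{2s}$. We may thus assume that $n\geq3$. Then \eqref{cond} holds, by assumption or by Lemma~\ref{lemcond}.

We shall use the mean value formula (see e.g. \cite{Bu}): if $\overline{B_r(x)}$ is contained in the set where \eqref{eq} holds, then
\begin{equation}\label{mv}
u(x)=\int_{\{|z|>r\}}P_r(z)u(x+z)\,\de z+\int_{B_r}\mathcal G_r(z)f(u(x+z))\,\de z\,.
\end{equation}
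Here $P_r(z)$ is a constant multiple of $r^{2s}(|z|^2-r^2)^{-s}|z|^{-n}$ with total mass one. The Green function $\mathcal G_r$ is nonnegative, and $\mathcal G_r\geq c_0r^{2s-n}$ in $B_{r/2}$.
\vskip5pt

\noindent{\it Step 1.} In the setting of Proposition~\ref{propmean}, averaging its conclusion over $r\in(1/4,1/2)$ gives $u(0)\leq CN$. Averaging \eqref{mv} over $r\in(1,2)$ and using $f\geq0$ gives $u(0)\geq-C\|u\|_{L^1_s}$. Hence $|u(0)|\leq CN$.

Now let $u$ be as in Theorem~\ref{thm1}, and set $S:=\sup_{x\in B_1}(1-|x|)^n|u(x)|<\infty$. For $x\in B_1$ and $d:=(1-|x|)/8$, the function $u(x+d\,\cdot)$ is a bounded stable solution in $B_4$ for the admissible nonlinearity $d^{2s}f$. Its $L^1_s$ norm is at most $Cd^{-n}\|u\|_{L^1_s}$, and its supremum in $B_4$ is at most $Cd^{-n}S$. Therefore $S\leq CS^{1/2}\|u\|^{1/2}_{L^1_s}+C\|u\|_{L^1_s}$, that is
\begin{equation}\label{sup}
S\leq C\|u\|_{L^1_s}\,.
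\end{equation}
\vskip5pt

\noindent{\it Step 2.} Let $x\in B_{3/4}$. We apply Proposition~\ref{propmean} to $u(x+\cdot/32)$ and use \eqref{sup}. It shows that $u(x)$ exceeds the mean of $u$ over $\partial B_r(x)$ by at most $C\|u\|_{L^1_s}r^\eps$, for every $r\leq1/64$. We insert this in \eqref{mv}, and we estimate the region $\{|z|>1/64\}$ by means of \eqref{sup}. Since $P_r$ is radial and $\eps<2s$, we obtain
$$\int_{B_{r/2}(x)}f(u)\leq C\|u\|_{L^1_s}\,r^{n-2s+\eps}\qquad\forall r\leq1/128\,.$$
Consequently, the nonnegative function $F:=f(u)\mathbf 1_{B_{3/4}}$ has integral at most $C\|u\|_{L^1_s}r^{n-2s+\eps}$ over every ball of radius $r$.

Let $u_1$ be the Riesz potential of $F$, so that $\fl u_1=F$. Summing over dyadic annuli, we find that $|u_1|\leq C\|u\|_{L^1_s}$ and
$$|u_1(x)-u_1(x')|\leq C\|u\|_{L^1_s}|x-x'|^\eps\qquad\forall x,x'\in\R^n\,.$$
Finally, $u-u_1$ is $s$-harmonic in $B_{3/4}$. Its $C^1$ norm in $B_{1/2}$ is thus at most $C\|u-u_1\|_{L^1_s}\leq C\|u\|_{L^1_s}$, which completes the proof.\qed

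\subsection{Proof of Theorem \ref{thm2}}
Write $L:=L_{n,s}\leq H_{n,s}$, and set $f_k(t):=Lk\log(1+e^t/k)$. These nonlinearities are admissible and nondecreasing. They increase to $Le^t$ as $k\to\infty$, and they satisfy $f_k'(t)\leq Le^t$.

Let $\mathbf G$ be the Green operator of $\fl$ in $B_1$. Let $u_0$ be the $s$-harmonic function in $B_1$ which equals $u_\star$ outside $B_1$. Then $u_0$ is bounded in $B_1$, and $u_\star=u_0+\mathbf G(Le^{u_\star})$. Starting from $u_\star$, the iterates of the map $u\mapsto u_0+\mathbf G(f_k(u))$ decrease to a solution $u_k$, with $u_0\leq u_k\leq u_{k+1}\leq u_\star$. The function $u_k$ is bounded in $B_1$ because $f_k(u_\star)\in L^p(B_1)$ for every $p<\infty$. It is stable by \eqref{hardy}, since $f_k'(u_k)\leq L|x|^{-2s}$. The norms $\|u_k\|_{L^1_s}$ are bounded.

The limit $w:=\lim_k(u_\star-u_k)\geq0$ satisfies $w=\mathbf G\big(L|x|^{-2s}(1-e^{-w})\big)$. Since $|x|^{-2s}\in L^{2n/(n+2s)}(B_1)$, the function $w$ belongs to $H^s(\R^n)$. Then \eqref{hardy} gives
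$$L\int\frac{w^2}{|x|^{2s}}\,\de x\leq\int\big|(-\Delta)^{\frac s2}w\big|^2\,\de x=L\int\frac{w(1-e^{-w})}{|x|^{2s}}\,\de x\,.$$
This forces $w=0$. Hence $u_k\uparrow u_\star$ almost everywhere, and $\sup_{B_{1/2}}u_k\to\infty$.\qed

\subsection{Proof of Corollary \ref{cor}}
Extend $f$ to $(-\infty,0)$ by its tangent line at $0$. Set $f_k(t):=\int_0^1f(t-\theta/k)\varrho(\theta)\,\de\theta$, where $\varrho\in C_c^\infty(0,1)$ is a probability density. The functions $f_k$ are smooth, convex, nondecreasing, and superlinear. They increase to $f$, and $f_k(0)>0$ for large $k$.

For every $\lambda<\lambda^*$, $u_\lambda$ is a bounded supersolution of \eqref{gelfand} with $f_k$ in place of $f$. The minimal solutions $u_{\lambda,k}\leq u_\lambda$ of these problems therefore exist, and they are stable by \cite{RS}. They increase with $k$ to a solution of \eqref{gelfand}, which is $u_\lambda$ by minimality. Theorem~\ref{thm1}, applied to $u_{\lambda,k}$ in small balls, gives
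$$\|u_\lambda\|_{L^\infty(K)}\leq C_{K,\Omega}\|u^*\|_{L^1(\Omega)}$$
for every compact set $K\subset\Omega$. Letting $\lambda\uparrow\lambda^*$ proves the first assertion.

If $\Omega$ is convex, we use the following estimate of \cite{RS}, proved there by moving planes. There are $d>0$ and $C_\Omega$ such that every bounded positive solution $u$ of \eqref{gelfand} satisfies $u\leq C_\Omega\|u\|_{L^1(\Omega)}$ at points within distance $d$ of $\partial\Omega$. Applied to $u_\lambda$, it yields the second assertion.\qed

\appendix

\section{}

This appendix contains the estimate on Gamma functions used in Proposition~\ref{propcoer}. We write $\psi:=\Gamma'/\Gamma$, and we recall that $n\geq3$.

\begin{lemma}\label{lemcond}
Condition \eqref{cond} holds for $3\leq n\leq7$. It implies $\alpha<2$, and thus $n\leq9$.
\end{lemma}

\begin{proof}
We have $L_{n,s}/H_{n,s}=G(1)G(2\alpha)/G(\alpha)^2$. This ratio is decreasing in $\alpha>0$, because $G'/G=\psi(\cdot+s)-\psi$ is decreasing. At $\alpha=2$, it equals $\frac{(2+s)(3+s)}{6(1+s)}<1$.

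For $n=7$, the function $s\mapsto\log(L_{7,s}/H_{7,s})$ vanishes at $s=0$. By concavity of $\psi$, its derivative satisfies
\begin{multline*}
\psi(1+s)+\psi(\tfrac72-s)-\psi(\tfrac74+\tfrac s2)-\psi(\tfrac74-\tfrac s2)\\
\geq\psi(1)+\psi(\tfrac72)-2\psi(\tfrac74)=4\log2+\tfrac25-\pi>0\,.\qedhere
\end{multline*}
\end{proof}

Given $\ell\geq 0$ and $y=\tau/2$, we set
\begin{gather*}
p:=\frac\ell2+1\,,\qquad q:=\frac\ell2+2\alpha\,,\qquad m:=\frac\ell2+\alpha\,,\qquad c:=\frac{1-s}2\,,\\
\beta:=q-p=2\alpha-1\,,\qquad\delta:=pq-m^2=\frac\ell2+\alpha(2-\alpha)\,.
\end{gather*}
Then
$$\rho(y):=\frac{\mathfrak m_0(\ell,\tau)}{\mathfrak a(\ell,\tau)}=\frac{G(p+iy)\,G(q-iy)}{|G(m+iy)|^2}\,.$$
Since $p+q=2m+1$, we have for real $x>-m$ and real $\eta$,
\begin{equation}\label{E}
E(x,\eta):=\frac{(p+x+i\eta)(q+x-i\eta)}{(m+x)^2+\eta^2}=1+\frac{\delta+x+i\beta\eta}{(m+x)^2+\eta^2}\,.
\end{equation}
We use the branch of $\log G$ on $\{\Re z>0\}$ which is real on the real axis, and we write $B:=\Im\log\rho(y)$. Finally, $j(\theta):=-\log\cos\theta$ for $|\theta|<\pi/2$. The function $j$ is even and convex, and its Taylor coefficients are nonnegative.

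\begin{lemma}\label{lemconv}
There is an even measure $\mu$ on $\R$ with positive density, depending only on $s$, such that $\mu(\R)=s$ and $\int\xi^2\,\de\mu\leq s/12$, and with the following property. For all $\ell$ and $y$, we have $|B|<s\pi/2$ and
\begin{equation}\label{conv}
\log\Re\rho(y)\geq\int_\R\log\Big(1+\frac{\delta-c}{(m-c)^2+(y+\xi)^2}\Big)\,\de\mu(\xi)+s(1-s)\,j(B/s)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\de\mu:=\frac{\sin\pi s}{\cosh2\pi\xi+\cos\pi s}\,\de\xi$. Its Fourier transform is $\sinh(st/2)/\sinh(t/2)$, see \cite[3.983]{GR}. Hence its mass is $s$, and its second moment is $s(1-s^2)/12$. For $\Re z>c$,
$$\psi(z+s)-\psi(z)=\int_0^\infty e^{-(z-c)t}\,\frac{\sinh(st/2)}{\sinh(t/2)}\,\de t=\int_\R\frac{\de\mu(\xi)}{z-c+i\xi}\,.$$
Since $G(z)\sim z^s$ at infinity, it follows that $\log G(z)=\int\log(z-c+i\xi)\,\de\mu(\xi)$. The numbers $p$, $q$, and $m$ exceed $c$, as $\alpha-c=(n-2)/4$. Therefore
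$$\log\rho(y)=\int_\R\log E(-c,y+\xi)\,\de\mu(\xi)\,.$$
The real part of $E(-c,\eta)$ is positive, so its argument $\theta(\eta)$ lies in $(-\pi/2,\pi/2)$. We have $B=\int\theta(y+\xi)\,\de\mu$ and $\log|E|=\log\Re E+j(\theta)$. Hence
$$\log\Re\rho(y)=\int_\R\log\Re E(-c,y+\xi)\,\de\mu+\int_\R j(\theta(y+\xi))\,\de\mu-j(B)\,.$$
By Jensen's inequality, the second integral is at least $s\,j(B/s)$. Also $j(B)\leq s^2j(B/s)$, and \eqref{conv} follows.
\end{proof}

\begin{remark}
For $\ell=0$, the inequality $\delta>c$ is equivalent to $n<2\big(s+2+\sqrt{2(s+1)}\big)$, the range of \cite{SP}. The next two lemmas are only needed between this bound and \eqref{cond}.
\end{remark}

In Lemmas~\ref{lemsmall} and \ref{lemlarge}, we assume that
\begin{equation}\label{window}
\ell=0\,,\qquad\alpha<2\,,\qquad\delta=\lambda(1-s)\ \text{ with }\ 0<\lambda\leq1/2\,.
\end{equation}
Then $\alpha>1$, since otherwise $\delta\geq\alpha>c$. Thus $(\alpha-1)^2=1-\delta\geq(1+s)/2$, and so
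\begin{equation}\label{range}
2+\sqrt2\leq q<4\,,\qquad\beta=q-1\geq1+\sqrt{2+2s}\,.
\end{equation}
As $\beta=n/2-1-s$ and $n\leq9$, this also forces $s<3/4$.

We take $y>0$ and set $Y:=y^2$. For $x\geq0$, let $M(x):=(\alpha+x)^2$ and $Q(x):=(1+x)(q+x)=M(x)+\delta+x$. The argument $\vartheta(x)$ of $E(x,y)$ and its derivative are given by
$$\tan\vartheta=\frac{\beta y}{Q+Y}\,,\qquad\omega:=-\vartheta'=\frac{\beta y\,Q'}{(Q+Y)^2+\beta^2Y}=\frac{\beta y\,(2x+q+1)}{((1+x)^2+Y)((q+x)^2+Y)}\,.$$
Euler's product formula for $\Gamma$ yields
\begin{equation}\label{series}
\log\rho(y)=\sum_{k\geq0}\big(\log E(k,y)-\log E(k+s,y)\big)\,.
\end{equation}
In particular, $B=\int_I\omega\,\de x$, where $I:=\bigcup_{k\geq0}[k,k+s]$.

\begin{lemma}\label{lemsmall}
Assume \eqref{window}. If $Y\leq1$, or if $Y\leq5/2$ and $\lambda\leq0.28$, then $\Re\rho(y)\geq\rho(0)$.
\end{lemma}

\begin{proof}
By \eqref{series}, $\log\Re\rho(y)-\log\rho(0)=S_1-S_2$, where
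$$S_1:=\int_I\omega\tan\vartheta\,\de x-j(B)\,,\qquad S_2:=\sum_{k\geq0}\big(J(k)-J(k+s)\big)\,,$$
and $J:=\log\frac QM-\log\frac{Q+Y}{M+Y}$.
\vskip5pt

\noindent{\it Step 1.} We bound $S_1$ from below. We have $\omega'/\omega\geq-\frac2{1+x}-\frac1{q+x}$ and $q>3$. Hence $x\mapsto(1+x)^{5/2}\omega(k+x)$ is nondecreasing on $[0,1]$ for each $k\geq0$. It follows that
$$\int_{k+s}^{k+1}\omega\geq(1-s)\kappa\int_k^{k+1}\omega\,,\qquad\kappa:=\frac{(1+s)^{-3/2}-2^{-3/2}}{(1-s)(1-2^{-3/2})}\,.$$
Thus $b(x):=\int_{I\cap(x,\infty)}\omega$ satisfies $b\leq(1-(1-s)\kappa)\vartheta$ on $I$. Since $j(B)=\int_I\omega\tan b\,\de x$, the convexity of $\tan$ gives
\begin{equation}\label{S1}
S_1\geq(1-s)\kappa\int_I\omega\tan\vartheta\,\de x\,.
\end{equation}
The number $\kappa$ decreases with $s$. It exceeds $0.59$ at $s=1/2$, and $0.48$ at $s=3/4$. By \eqref{range}, $\beta^2>5.82$ for all $s$, and $\beta^2>7.46$ for $s\geq1/2$. Therefore
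\begin{equation}\label{kb}
\kappa\beta^2>3.4\,.
\end{equation}
\vskip5pt

\noindent{\it Step 2.} We bound $S_2$ from above. Setting $M_\nu:=M+\nu(\delta+x)$, we have $J=(\delta+x)K$ with
$$K(x):=\int_0^1\Big(\frac1{M_\nu}-\frac1{M_\nu+Y}\Big)\,\de\nu\,.$$
We claim that $K$ is the Laplace transform of a nonnegative function. Indeed, $M_\nu=(x+m_\nu)^2+Z_\nu$ with $m_\nu:=\alpha+\nu/2$ and $-m_\nu^2<Z_\nu\leq0$. For $Z>-m_\nu^2$,
$$\frac1{(x+m_\nu)^2+Z}=\int_0^\infty e^{-(x+m_\nu)t}\,\frac{\sin(\sqrt Z\,t)}{\sqrt Z}\,\de t\,.$$
The quotient $\sin(\sqrt Z\,t)/\sqrt Z$ is decreasing in $Z\leq0$, and it is at most $t$ for $Z\geq0$. On $[Z_\nu,\infty)$ it is thus maximal at $Z_\nu$, which proves the claim.

Next, for $t>0$,
$$\sum_{k\geq0}\big(ke^{-kt}-(k+s)e^{-(k+s)t}\big)=-\frac{\de}{\de t}\,\frac{1-e^{-st}}{1-e^{-t}}\leq0\,.$$
Consequently $\sum_k\big(kK(k)-(k+s)K(k+s)\big)\leq0$, the series converging absolutely since $K=O(x^{-4})$. Using $M\leq M_\nu$ and $M_\nu'\leq Q'$, we obtain
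\begin{equation}\label{S2}
S_2\leq\delta\int_I(-K')\,\de x\leq\delta\int_I\frac{YQ'(2M+Y)}{M^2(M+Y)^2}\,\de x=\frac{\delta}{\beta^2}\int_IR\,\omega\tan\vartheta\,\de x\,,
\end{equation}
where
$$R:=\frac{(2M+Y)(Q+Y)^3}{M^2(M+Y)^2}\,\big(1+\tan^2\vartheta\big)\,.$$
\vskip5pt

\noindent{\it Step 3.} By \eqref{range}, we have $M\geq\alpha^2>2.9$, $Q/M\leq1+\frac1{4\alpha(\alpha-1)}<1.21$, and $\tan\vartheta\leq3y/(4+Y)$. Setting $\eta:=Y/2.9$, we get
$$R\leq\frac{(2+\eta)(1.21+\eta)^3}{(1+\eta)^2}\Big(1+\frac{9Y}{(4+Y)^2}\Big)\,.$$
The right hand side increases with $Y\in[0,4]$. It is less than $6.7$ at $Y=1$, and less than $11.3$ at $Y=5/2$. In both cases of the statement, we thus have $\lambda R<3.4$. Then \eqref{S1}, \eqref{kb}, and \eqref{S2} give $S_1\geq S_2$.
\end{proof}

\begin{lemma}\label{lemlarge}
Assume \eqref{window}. If $Y\geq5/2$, or if $Y\geq1$ and $\lambda\geq0.28$, then $\log\Re\rho(y)\geq c_0/(1+Y)$.
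\end{lemma}

\begin{proof}
{\it Step 1.} Let $d:=(1-c)(q-c)=(\alpha-c)^2+\delta-c$. By \eqref{range}, $d>1.45$. The inequality $\log(1-x)\geq-x/(1-x)$ shows that the integrand in \eqref{conv} is at least $-(c-\delta)/(d+(y+\xi)^2)$. Moreover,
$$\frac{d+Y}{d+(y+\xi)^2}\leq1+\frac{|\xi|}{\sqrt d}+\frac{\xi^2}d\,.$$
The integral of the right hand side against $\mu$ is at most $s\big(1+(12d)^{-1/2}+(12d)^{-1}\big)<1.3\,s$. Hence \eqref{conv} yields
\begin{equation}\label{large}
\log\Re\rho(y)\geq\frac{1.3\,s(1-s)}{d+Y}\Big(W-\frac12+\lambda\Big)\,,\qquad W:=\frac{(d+Y)\,j(B/s)}{1.3}\,.
\end{equation}
\vskip5pt

\noindent{\it Step 2.} We now bound $B$ from below. A direct computation gives
$$\frac{\omega'}\omega=\frac2{Q'}-\frac{2Q'(Q+Y)}{(Q+Y)^2+\beta^2Y}\leq\frac2{Q'}-\frac{2Q'}{Q+Y+\beta^2}\,.$$
Since $(Q')^2=4Q+\beta^2$, the function $\omega$ is nonincreasing if $Y\leq3q$. In particular, $B\geq s\,\vartheta(0)$ for $Y\leq10$. For any $Y$ we have $\omega'/\omega\leq2/(q+1)<1/2$, and so
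$$B\geq\frac{e^{s/2}-1}{e^{1/2}-1}\,\vartheta(0)\geq0.77\,s\,\vartheta(0)\,.$$
Furthermore, $\tan\vartheta(0)=(q-1)y/(q+Y)$ increases with $q$. By \eqref{range},
$$\tan^2\vartheta(0)\geq z:=\frac{5.8\,Y}{(3.42+Y)^2}\,,\qquad\text{and}\quad z<0.424\,.$$
\vskip5pt

\noindent{\it Step 3.} The function $h(Y):=Y(1.45+Y)/(3.42+Y)^2$ is increasing, with $h(1)>0.125$, $h(5/2)>0.281$, and $h(10)>0.63$.

If $Y\leq10$, then $j(B/s)\geq\frac12\log(1+z)\geq z/(2+z)$, so $W\geq1.84\,h(Y)$. This gives $W>0.23$ for $1\leq Y\leq10$, and $W>0.51$ for $5/2\leq Y\leq10$.

If $Y\geq10$, then $j(B/s)\geq\frac12(0.77)^2\sin^2\vartheta(0)\geq\frac12(0.77)^2z/(1+z)$, so $W\geq0.92\,h(Y)>0.57$.

In both cases of the statement, we find $W-\frac12+\lambda\geq0.01$, and we conclude by \eqref{large}.
\end{proof}

\begin{proposition}\label{propgamma}
If \eqref{cond} holds, then $\Re\rho(y)-1\geq c_0(1+\ell+|y|)^{-2}$ for all $\ell\geq0$ and $y\in\R$.
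\end{proposition}

\begin{proof}
By Lemma~\ref{lemcond}, $\alpha<2$. If $\ell\geq1$, then $\delta-c\geq s/2$, and the claim follows from \eqref{conv} by restricting the integral to $[-1,1]$. The same argument applies if $\ell=0$ and $\delta>c$.

In the remaining case \eqref{window} holds. Condition \eqref{cond} states that $\rho(0)>1$, and $\Re\rho$ is even in $y$. Each $y>0$ is covered by Lemma~\ref{lemsmall} or by Lemma~\ref{lemlarge}, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bre} H. Brezis, Is there failure of the inverse function theorem?, in {\it Morse theory, minimax theory and their applications to nonlinear differential equations}, Int. Press (2003), 23--33.

\bibitem{BV} H. Brezis, J.L. V\'azquez, Blow-up solutions of some nonlinear elliptic problems, {\it Rev. Mat. Univ. Complut. Madrid} {\bf 10} (1997), 443--469.

\bibitem{Bu} C. Bucur, Some observations on the Green function for the ball in the fractional Laplace framework, {\it Commun. Pure Appl. Anal.} {\bf 15} (2016), 657--699.

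\bibitem{Ca} X. Cabr\'e, Regularity of minimizers of semilinear elliptic problems up to dimension 4, {\it Comm. Pure Appl. Math.} {\bf 63} (2010), 1362--1380.

\bibitem{CC} X. Cabr\'e, A. Capella, Regularity of radial minimizers and extremal solutions of semilinear elliptic equations, {\it J. Funct. Anal.} {\bf 238} (2006), 709--733.

\bibitem{CCS} X. Cabr\'e, E. Cinti, J. Serra, Stable $s$-minimal cones in $\R^3$ are flat for $s\sim1$, {\it J. Reine Angew. Math.} {\bf 764} (2020), 157--180.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, {\it Acta Math.} {\bf 224} (2020), 187--252.

\bibitem{CSP} X. Cabr\'e, T. Sanz-Perela, A universal H\"older estimate up to dimension 4 for stable solutions to half-Laplacian semilinear equations, {\it J. Differential Equations} {\bf 317} (2022), 153--195.

\bibitem{CS} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, {\it Comm. Partial Differential Equations} {\bf 32} (2007), 1245--1260.

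\bibitem{CDDS} A. Capella, J. D\'avila, L. Dupaigne, Y. Sire, Regularity of radial extremal solutions for some non-local semilinear equations, {\it Comm. Partial Differential Equations} {\bf 36} (2011), 1353--1384.

\bibitem{CSV} E. Cinti, J. Serra, E. Valdinoci, Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces, {\it J. Differential Geom.} {\bf 112} (2019), 447--504.

\bibitem{CoCo} A. C\'ordoba, D. C\'ordoba, A maximum principle applied to quasi-geostrophic equations, {\it Comm. Math. Phys.} {\bf 249} (2004), 511--528.

\bibitem{CR} M.G. Crandall, P.H. Rabinowitz, Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems, {\it Arch. Rational Mech. Anal.} {\bf 58} (1975), 207--218.

\bibitem{DdPW} J. D\'avila, M. del Pino, J. Wei, Nonlocal $s$-minimal surfaces and Lawson cones, {\it J. Differential Geom.} {\bf 109} (2018), 111--175.

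\bibitem{DKK} B. Dyda, A. Kuznetsov, M. Kwa\'snicki, Fractional Laplace operator and Meijer G-function, {\it Constr. Approx.} {\bf 45} (2017), 427--448.

\bibitem{GR} I.S. Gradshteyn, I.M. Ryzhik, {\it Table of integrals, series, and products}, 7th edition, Academic Press (2007).

\bibitem{Herb} I.W. Herbst, Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$, {\it Comm. Math. Phys.} {\bf 53} (1977), 285--294.

\bibitem{HY1} A. Hyder, W. Yang, Classification of stable solutions to a non-local Gelfand--Liouville equation, {\it Int. Math. Res. Not.} (2022).

\bibitem{HY2} A. Hyder, W. Yang, Partial regularity of stable solutions to the fractional Gel'fand--Liouville equation, {\it Adv. Math.} {\bf 389} (2021).

\bibitem{MP} V. Millot, M. Pegon, Minimizing $1/2$-harmonic maps into spheres, {\it Calc. Var. Partial Differential Equations} {\bf 59} (2020); arXiv:1901.05790.

\bibitem{Ne} G. Nedev, Regularity of the extremal solution of semilinear elliptic equations, {\it C. R. Acad. Sci. Paris S\'er. I} {\bf 330} (2000), 997--1002.

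\bibitem{Ro} X. Ros-Oton, Regularity for the fractional Gelfand problem up to dimension 7, {\it J. Math. Anal. Appl.} {\bf 419} (2014), 10--19.

\bibitem{RS} X. Ros-Oton, J. Serra, The extremal solution for the fractional Laplacian, {\it Calc. Var. Partial Differential Equations} {\bf 50} (2014), 723--750.

\bibitem{SP} T. Sanz-Perela, Regularity of radial stable solutions to semilinear elliptic equations for the fractional Laplacian, {\it Commun. Pure Appl. Anal.} {\bf 17} (2018), 2547--2575.

\bibitem{Ts} R. Tsiamis, Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero, preprint (2026), arXiv:2608.21340.

\bibitem{Ya} D. Yafaev, Sharp constants in the Hardy--Rellich inequalities, {\it J. Funct. Anal.} {\bf 168} (1999), 121--144.

\end{thebibliography}

\end{document}
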